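\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\PP}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\LL}{\mathcal L}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\virt}[1]{[#1]^{\operatorname{virt}}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\hg}[2]{\langle #1\rangle_{#2}}
\newcommand{\tX}{\widetilde X}
\newcommand{\tL}{\widetilde L}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{applem}{Lemma}[section]

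\begin{document}

\title{Non-toric divisors and mirror formulae}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hypersurface $Y$ in a toric variety $X$ which is nef but not ample can have divisor classes that do not come from $X$. The quantum Lefschetz theorem then computes only sums of invariants of $Y$ over several curve classes. We compute the individual summands in genus zero. We do this for all of Batyrev's Calabi--Yau threefolds, starting from an explicit hypergeometric series. In arbitrary dimension we do it under a combinatorial condition which holds for all very ample hypersurfaces and for every nef class divisible by an integer greater than two. The main tool is a recursion formula valid for every smooth hypersurface.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The aim of quantum Lefschetz theory}
Let $X$ be a smooth projective toric variety and $i\colon Y\hookrightarrow X$ a smooth hypersurface. For very ample $Y$, Battistella and Nabijou adapt the recursion of Gathmann \cite{Ga} to recover the genus zero quasimap invariants of $Y$ from those of $X$. They give an algorithm in general, and a closed formula when $-K_Y$ is nef \cite[Theorems B and C]{BN}. In Gromov--Witten theory, the formula of Coates and Givental \cite{CG} applies to every nef $Y$. These results concern \emph{restricted} invariants, whose insertions are pulled back from $X$.

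If $Y$ is ample of dimension at least three, the restricted classes separate the curve classes of $Y$. This fails for nef hypersurfaces. A toric divisor can meet $Y$ in several components, called \emph{non-toric divisors}, and only their sum is restricted. The theorems above then give the total of the invariants along each fibre of $H_2(Y)\to H_2(X)$. The problem already occurs for Batyrev's Calabi--Yau threefolds, where non-toric divisors account for the correction term in the formula for $h^{1,1}$ \cite{Bat}. Our aim is to extend the quantum Lefschetz theorem to these insertions, and so to individual curve classes.

\subsection{Results}
Let $L$ be a nef line bundle on $X$ with polytope $\Delta$, and let $Y\in|L|$ be general. All invariants have genus zero, and curve classes are taken modulo torsion.

\subsubsection{Construction and recursion}
Non-toric divisors lie over certain edges of $\Delta$, which we call \emph{split}. Let $A(Y)\subseteq H^*(Y)$ be spanned by the restricted classes and by the connected components of the strata of $Y$ lying over split edges (\S\ref{sec:toric}). We reach these classes through a recursion formula for an arbitrary smooth hypersurface (Theorem \ref{thmC}). It passes information to the hypersurface in non-negative degree, and back to the ambient space in negative degree.

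\subsubsection{Application 1: quantum Lefschetz with non-toric insertions}

\begin{introthm}[Theorem \ref{thm:algorithm}]\label{thmA}
Suppose that
\begin{equation}\tag{$*$}\label{star}
\text{every face $F\subseteq\Delta$ with $\dim F\geq2$ has a lattice point on no split edge of $F$.}
\end{equation}
Then an explicit algorithm computes the descendant Gromov--Witten and quasimap invariants of $Y$ with insertions in $A(Y)$ from the invariants of $X$ and its toric strata. If $\dim\Delta\geq4$, it computes these Gromov--Witten invariants separately for each class in $H_2(Y)$.
\end{introthm}

There is no condition on $K_Y$. If $L$ is very ample and $\dim X\geq3$ there are no split edges, and we recover the absolute part of \cite[Theorem B]{BN}. Condition \eqref{star} also holds whenever $L$ is divisible by an integer greater than two, since every two-dimensional face then has an interior lattice point.

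\subsubsection{Application 2: Calabi--Yau threefolds}
For Batyrev's threefolds we remove \eqref{star} and obtain a more explicit answer. Such a threefold is given by a four-dimensional reflexive polytope $\Delta$ and a triangulation. We use \emph{adapted} triangulations (\S\ref{sec:setup}). These exist for every $\Delta$. The other triangulations give flops of $Y$, whose invariants follow from those of $Y$ by the theorem of Li and Ruan \cite{LR}. Call a facet of $\Delta$ \emph{exceptional} if it is a tetrahedron whose lattice points all lie on two opposite split edges.

\begin{introthm}[Theorem \ref{thm:CY}]\label{thmB}
Let $\Delta$ be any four-dimensional reflexive polytope, and let $Y$ be the Calabi--Yau threefold given by an adapted triangulation. Then $Y$ is a hypersurface in an explicit blow-up $\tX$ of $X$ such that $H^2(\tX,\QQ)\to H^2(Y,\QQ)$ is surjective. The $J$-function of $\tX$ is obtained from a hypergeometric series by Birkhoff factorisation, and the following hold.
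\begin{enumerate}
\item[(i)] If $\Delta$ has no exceptional facet, then $Y$ is nef in $\tX$. The series
\[
\sum_\beta q^\beta\prod_{j=1}^{Y\cdot\beta}(Y+jz)\cdot i^*J^{\tX}_\beta(z)
\]
lies on the Lagrangian cone of $Y$, and determines the invariant $N_\beta$ for every $\beta\in H_2(Y)$.
\item[(ii)] In general, the classes of negative degree on $Y\subset\tX$ contribute only through multiple covers of finitely many explicit $(-1,-1)$-curves. Theorem \ref{thmC} then determines every $N_\beta$ from the same hypergeometric series.
\end{enumerate}
\end{introthm}

\subsection{Plan of the paper}
In \S\ref{sec:prelim} we fix conventions. In \S\ref{sec:recursion} we prove the recursion formula. It is stated for series in monomials $\fa=q^\beta t_1^{n_1}\cdots t_r^{n_r}$, where each parameter $t_j$ is given a weight $w_j\in\{0,-1\}$. The weight of $\fa$ is
\[
k(\fa)=Y\cdot\beta+\sum_j n_jw_j .
\]

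\begin{introthm}[Theorem \ref{thm:recursion}]\label{thmC}
Let $i\colon Y\hookrightarrow X$ be any smooth hypersurface in a smooth projective variety. Prescribe the polynomial part of $f_\fa$ when $k(\fa)\geq0$, and that of $g_\fa$ when $k(\fa)<0$. Then there are unique points $f=\sum\fa f_\fa$ and $g=\sum\fa g_\fa$ on the Lagrangian cones of $X$ and $Y$ which have these polynomial parts and satisfy
\begin{align}
g_\fa&=\prod_{j=1}^{k}(Y+jz)\cdot i^*f_\fa &&\text{if } k=k(\fa)\geq0,\label{eq:pos}\\
f_\fa&=\prod_{j=k+1}^{-1}(Y+jz)\cdot i_*g_\fa &&\text{if } k=k(\fa)<0.\label{eq:neg}
\end{align}
\end{introthm}

In \S\ref{sec:lefschetz} we prove Theorem \ref{thmA}, by applying \eqref{eq:pos} to $Y\subset X$ and \eqref{eq:neg} to the boundary divisors of $Y$. In \S\ref{sec:CY} we prove Theorem \ref{thmB} and compare our results with earlier work. Appendix \ref{app} recalls a lemma on twisted invariants.

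\subsection{Future directions}
One would like Theorem \ref{thmA} without \eqref{star}. Apart from the case of Batyrev's threefolds, we have not proved this. Lemma \ref{lem:negative} shows the difficulty: a face violating \eqref{star} can contain subtori joining different non-toric divisors. We also do not treat relative invariants, or insertions outside $A(Y)$. For Calabi--Yau threefolds the latter is no loss, since the numbers $N_\beta$ determine the whole genus zero theory.

\subsection{Table of notation}\leavevmode

\medskip
\begin{center}
\begin{tabular}{rl}
$\LL_Z$ & the Lagrangian cone of $Z$; see \S\ref{sec:cones}\\
$\hg{A}{d}$ & the product $\prod_{j\leq d}(A+jz)/\prod_{j\leq0}(A+jz)$\\
$v_\rho$, $D_\rho$, $u_\rho$ & the generator, divisor and Cox coordinate of a ray $\rho$\\
$O_\tau$, $X_\tau$, $Y_\tau$ & the orbit of a cone $\tau$, its closure, and $Y\cap X_\tau$\\
$\hgt_\rho$, $F_\tau$ & height functions and faces of $\Delta$; see \S\ref{sec:toric}\\
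$W$, $R$, $U$, $V$ & the master space and its divisors; see \S\ref{sec:master}\\
$P$, $\tL$ & the marked divisor of $Y$, and $L|_Y-P$; see \S\ref{sec:setup}
\end{tabular}
\end{center}

\section{Lagrangian cones and toric hypersurfaces}\label{sec:prelim}

\subsection{Lagrangian cones}\label{sec:cones}
We write $H^*(Z)$ for the even rational cohomology of a smooth projective variety $Z$. Monomials have the form $\fa=q^\beta t^n$ with $\beta$ effective. We consider series $f=\sum\fa f_\fa$ with $f_\fa\in H^*(Z)[z,z^{-1}]$. The symbols $[\,\cdot\,]_+$ and $[\,\cdot\,]_-$ denote the parts with non-negative and negative powers of $z$.

Up to the sign of $z$, Givental's cone $\LL_Z$ consists of the series
\begin{equation}\label{eq:cone}
f=z+\mathbf t(z)+\sum_{\beta,n}\frac{q^\beta}{n!}(\ev_0)_*\left(\frac{\prod_{j=1}^n\ev_j^*\mathbf t(-\psi_j)}{z-\psi_0}\cap\virt{\Mbar_{0,n+1}(Z,\beta)}\right).
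\end{equation}
Here the \emph{input} $\mathbf t=\sum_{\fa\neq1}\fa\,[f_\fa]_+$ is arbitrary. The point with input zero is the $J$-function $J^Z$. Terms of \eqref{eq:cone} with $\beta=0$ have $n\geq2$. Hence $[f_\fa]_-$ depends only on the $[f_\fb]_+$ with $\fb$ a proper divisor of $\fa$. All our inductions rest on this fact.

For a subvariety we push curve classes forward to the ambient space. For a disconnected variety, \eqref{eq:cone} is read component by component.

\subsection{Toric hypersurfaces}\label{sec:toric}
Let $X$, $L$, $\Delta$ and $Y$ be as in the introduction. Thus $Y$ is cut out by a general linear combination $s$ of the monomials $\chi^m$, for lattice points $m\in\Delta$. Put
\[
\hgt_\rho(m)=\langle m,v_\rho\rangle-\min_\Delta\langle\,\cdot\,,v_\rho\rangle .
\]
The section $\chi^m$ of $L$ has divisor $\sum_\rho\hgt_\rho(m)D_\rho$. For a cone $\tau$, let $F_\tau$ be the face on which $\hgt_\rho$ vanishes for all $\rho\in\tau$. Only the monomials in $F_\tau$ are non-zero on $X_\tau$.

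By Bertini's theorem $Y$ is transverse to every stratum. If $F_\tau$ is a vertex, then $Y_\tau$ is empty. If $\dim F_\tau\geq2$, it is connected. Suppose that $F_\tau$ is an edge $E$, with lattice length $k_E$ and primitive direction $m_E$. The part of $s$ supported on $E$ is a monomial times a polynomial of degree $k_E$ in $\chi^{m_E}$. We call the zeros of this polynomial the \emph{roots} of $E$. Then $Y_\tau$ is the union of the fibres of $\chi^{m_E}\colon X_\tau\to\PP^1$ over the roots. Each fibre is a smooth toric variety whose cohomology is restricted from $X_\tau$.

\begin{dfn}
An edge $E$ is \emph{split} if $k_E\geq2$ and $E=F_\rho$ for some ray $\rho$. A \emph{boundary class} on $Y_\tau$ is the class of a connected component of $Y_\sigma$, where $\sigma\supseteq\tau$ and $F_\sigma$ is a split edge. The space $A(Y_\tau)$ is spanned by the boundary classes and the classes restricted from $X_\tau$.
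\end{dfn}

\begin{lem}\label{lem:A}
The spaces $A(Y_\tau)$ are preserved by multiplication by toric divisors, and by pull-back and push-forward along inclusions of strata. If $\dim\Delta\geq4$, then $H^2(Y)\subseteq A(Y)$.
\end{lem}

\begin{proof}
A component of $Y_\sigma$ over an edge is a toric variety, and its toric strata are components of deeper strata over the same edge. Together with transversality, this gives the first claim.

For the second, let $T\subset X$ be the torus. The Lefschetz theorem for hypersurfaces in tori \cite{DK} gives $H^2(Y\cap T)=H^2(T)$, which has weight four. So $H^2(Y)\to H^2(Y\cap T)$ is zero, and $H^2(Y)$ is spanned by the components of the divisors $Y_\rho$.
\end{proof}

\section{Recursion formula}\label{sec:recursion}

In this section $X$ is any smooth projective variety and $Y$ is any smooth divisor, possibly disconnected. Note that $1/\hg{A}{d}$ is a polynomial divisible by $A$ when $d<0$. In particular, $1/\hg{0}{d}=0$ for $d<0$.

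\subsection{The master space}\label{sec:master}
Let $W$ be the blow-up of $X\times\mathbb A^1$ along $Y\times0$, and let $\CC^*$ act on $\mathbb A^1$ with weight $\lambda$. Let $R$ be the exceptional divisor, and let $U$ and $V$ be the strict transforms of $Y\times\mathbb A^1$ and $X\times0$. The fixed loci are $V\cong X$ and $R\cap U\cong Y$. With $\omega=\lambda-Y$, the equivariant divisor classes restrict as
\[
(R,U,V)|_X=(Y,0,\omega),\qquad (R,U,V)|_Y=(\lambda,-\omega,0).
\]
The normal bundle of $X$ has Chern root $\omega$, and that of $Y$ has Chern roots $\lambda$ and $-\omega$. The two fixed loci are joined by the fibres of $R\to Y$, on which $(R,U,V)$ has degree $(-1,1,1)$. We record a curve class lying over $\beta$ and having degree $m$ on $R$ by $q^\beta Q^{-m}$. Put
\[
\epsilon_j=\frac{\prod_{l=1}^{j-1}(Y+l\omega/j)}{\prod_{0<|l|\leq j}(l\omega/j)}.
\]

\begin{lem}\label{lem:loc}
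Let $J$ be a point of the equivariant cone of $W$ whose input has coefficients in $H^*_{\CC^*}(W)[z]$.
\begin{enumerate}
\item[(i)] The expansion of $J$ at $z=\infty$ has coefficients in $H^*_{\CC^*}(W)$, without inverting $\lambda$.
\item[(ii)] The coefficients of $J|_X$ and $J|_Y$ are rational in $z$. Their expansions at $z=0$ lie on the cones of $X$ and $Y$ twisted by the inverse Euler classes of the normal bundles.
\item[(iii)] The sums of their principal parts at $z\neq0,\infty$ are, respectively,
\begin{equation}\label{eq:poles}
\sum_{j\geq1}Q^j\,i_*\left(\frac{\omega\epsilon_j}{\omega+jz}\,J|_Y(-\omega/j)\right)
\quad\text{and}\quad
\sum_{j\geq1}Q^j\,\frac{\lambda\omega\epsilon_j}{\omega-jz}\,i^*J|_X(\omega/j).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Since $W$ is projective over $\mathbb A^1$, the evaluation maps are proper. This gives (i). The rest is the usual application of virtual localisation \cite{GP} to the cone, as in \cite{Giv,Br}.

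Consider first the fixed maps for which the marking $x_0$ lies at one end of a degree $j$ cover of a fibre of $R\to Y$. Such covers are parametrised by $Y$ and have $j$ automorphisms. The denominator of $\epsilon_j$ is the Euler class of the moving part of $H^0(T_{R/Y})$ on the cover. The numerator is that of $H^1(\OO(R))$. We have $\psi_0=-\omega/j$ if $x_0$ maps to $X$, and $\psi_0=\omega/j$ if it maps to $Y$. Restriction to the fixed locus contributes the Euler class $\omega$ or $-\lambda\omega$. Summing over everything attached at the other end gives the restriction of $J$ to the other fixed locus, evaluated at $z=\psi_0$. These maps therefore contribute \eqref{eq:poles}.

For every other fixed map, $x_0$ lies on a stable map to a fixed locus. These contribute the last term of \eqref{eq:cone} for the twisted theory. Its input is the restricted input of $J$ plus \eqref{eq:poles}. Each coefficient of this term is a polynomial in $z^{-1}$.
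\end{proof}

\subsection{A hypergeometric series on the master space}
Suppose that $f$ and $g$ satisfy \eqref{eq:pos} and \eqref{eq:neg}. We do not yet assume that they lie on the cones. Define
\[
I=\sum_\fa\ \sum_{m\leq\max(k,0)}\fa\,Q^{-m}I_{\fa,m},\qquad
I_{\fa,m}=\frac{1}{\hg{R}{m}\hg{U}{k-m}\hg{V}{-m}}\cdot
\begin{cases}\hg{Y}{k}\,f_\fa&\text{if }k\geq0,\\ g_\fa&\text{if }k<0,\end{cases}
\]
where $k=k(\fa)$. The case $k<0$ needs a convention. If $m<0$ the prefactor is divisible by $R$, and $Rg_\fa$ means the push-forward from $R$ of the pull-back of $g_\fa$. If $m=0$ the prefactor is divisible by $U$, and $Ug_\fa$ is defined in the same way. The expansion of $I$ at $z=\infty$ then has coefficients in $H^*_{\CC^*}(W)$. In all cases
\begin{equation}\label{eq:restrictions}
I_{\fa,m}|_X=\frac{\prod_{l=m+1}^{k}(Y+lz)}{\hg{0}{k-m}\hg{\omega}{-m}}\,f_\fa,\qquad
I_{\fa,m}|_Y=\frac{g_\fa}{\hg{\lambda}{m}\hg{-\omega}{k-m}\hg{0}{-m}},
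\end{equation}
where the first expression is zero for $m>k$.

\begin{lem}\label{lem:Ipoles}
The series $I$ satisfies Lemma \ref{lem:loc}(iii).
\end{lem}

\begin{proof}
Let $m\leq k$. By \eqref{eq:pos} and \eqref{eq:neg}, the class $f_\fa\prod_{l=m+1}^k(Y+lz)$ restricts to $g_\fa/\hg{Y}{m}$ on $Y$. If $m<0$, it equals $i_*g_\fa\cdot\prod_{l=m+1}^{-1}(Y+lz)$. The non-zero poles in \eqref{eq:restrictions} come from the factors $\omega+jz$ of $\hg{\omega}{-m}$ and the factors $-\omega+jz$ of $\hg{-\omega}{k-m}$. To compute the residues, apply the identity
\[
\hg{A}{d}=\hg{A}{e}\,\hg{A+ez}{d-e}
\]
to $A=R,U,V$ with $e=-j,j,j$.

At $z=-\omega/j$ we have $(Y,0,\omega)+(-j,j,j)z=(\lambda,-\omega,0)$. So the value there of $(\omega+jz)I_{\fa,m}|_X$ is the push-forward of $I_{\fa,m+j}|_Y$ multiplied by
\[
\frac{\prod_{l=1}^{j-1}(Y-lz)}{\hg{0}{j}\hg{\omega}{j-1}}=\omega\epsilon_j .
\]
At $z=\omega/j$ we have $(\lambda,-\omega,0)+(-j,j,j)z=(Y,0,\omega)$. So the value there of $(-\omega+jz)I_{\fa,m}|_Y$ is $i^*I_{\fa,m+j}|_X$ multiplied by
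\[
\frac{1}{\hg{\lambda}{-j}\hg{-\omega}{j-1}\hg{0}{j}}=-\lambda\omega\epsilon_j .
\]
Both sides of the first relation vanish if $m>k$ or $m>-j$. Both sides of the second vanish if $m>0$ or $m>k-j$. This proves \eqref{eq:poles}.
\end{proof}

\begin{lem}\label{lem:Icone}
Let $f\in\LL_X$ and $g\in\LL_Y$ be arbitrary. The two series whose coefficients are the right-hand sides of \eqref{eq:restrictions} lie on the twisted cones of Lemma \ref{lem:loc}(ii).
\end{lem}

\begin{proof}
Remove the factor $1/\hg{\omega}{-m}$ from the first series, and the factor $1/(\hg{\lambda}{m}\hg{-\omega}{k-m})$ from the second. Summing over $m$ leaves
\[
\sum_\fa\fa\,Q^{-k(\fa)}(1+Q)^{Y/z+k(\fa)}f_\fa\qquad\text{and}\qquad e^{Q/z}g .
\]
The Novikov variables of the fixed locus $X$ are $q^\beta Q^{-Y\cdot\beta}$. The first series therefore lies on $\LL_X$, by the divisor equation and the substitution $t_j\mapsto t_jQ^{-w_j}(1+Q)^{w_j}$. The second lies on $\LL_Y$ by the string equation. By Lemma \ref{lem:twist}, restoring the factors gives points of the twisted cones.
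\end{proof}

\subsection{Recursion formula for a smooth pair}

\begin{thm}\label{thm:recursion}
For $\fa\neq1$, prescribe $[f_\fa]_+$ if $k(\fa)\geq0$ and $[g_\fa]_+$ if $k(\fa)<0$. There are unique $f\in\LL_X$ and $g\in\LL_Y$ with these inputs which satisfy \eqref{eq:pos} and \eqref{eq:neg}.
\end{thm}

\begin{proof}
The polynomial parts of \eqref{eq:pos} and \eqref{eq:neg} determine the remaining inputs, one monomial at a time. This defines $f\in\LL_X$ and $g\in\LL_Y$ uniquely. We prove the full equations by induction.

Fix $\fa$, assume the equations for its proper divisors, and discard all monomials in $q,t$ which do not divide $\fa$. Let $\delta$ be the left side minus the right side of the equation for $\fa$. It contains only negative powers of $z$. Subtract $\delta$ from $g_\fa$ if $k\geq0$, and from $f_\fa$ if $k<0$. The modified pair satisfies the equations, so it defines a series $I$. Let $J$ be the point of the equivariant cone of $W$ with the same polynomial part at $z=\infty$.

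Put $\fb_0=\fa$ if $k\geq0$, and $\fb_0=\fa Q^{-k}$ if $k<0$. By Lemma \ref{lem:Icone}, the restrictions of $I$ agree with points of the twisted cones, except at multiples of $\fb_0$.

Let $\fb$ divide $\fb_0$, and suppose that $J$ and $I$ agree at the proper divisors of $\fb$. Consider the restrictions of $D=J_\fb-I_\fb$ to the fixed loci. They vanish at $z=\infty$. By Lemmas \ref{lem:loc} and \ref{lem:Ipoles} they have no poles away from $z=0$, so they equal their principal parts at $z=0$. On a twisted cone, the principal part at $z=0$ of a coefficient is determined by the earlier coefficients. Hence $D=0$ if $\fb\neq\fb_0$. By induction we reach $\fb=\fb_0$, where the same argument gives
\begin{align*}
D|_Y&=\bigl[\delta/\hg{-\omega}{k}\bigr]_-,\qquad D|_X=0&&\text{if }k\geq0,\\
D|_X&=\bigl[\delta/\hg{\omega}{-k}\bigr]_-&&\text{if }k<0.
\end{align*}
The expansions here are taken at $z=0$.

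The coefficients of $D$ lie in $H^*_{\CC^*}(W)$. Suppose $k\geq0$. The restrictions of a class to the two sections of the $\PP^1$-bundle $R\to Y$ differ by a multiple of $\omega$. So $D|_Y$ is a polynomial in $\lambda$ divisible by $\lambda-Y$. It is bounded as $\lambda\to\infty$, and hence is zero. If $k<0$, then $D|_X$ is a polynomial in $\lambda$ which tends to zero as $\lambda\to\infty$, so it too is zero. In both cases the denominator is invertible at $z=0$. Looking at the most negative power of $z$ shows that $\delta=0$.
\end{proof}

\begin{remark}\label{rem:run}
Given the earlier coefficients, the pair $(f_\fa,g_\fa)$ is computed as follows. If $k(\fa)\geq0$, obtain $f_\fa$ from \eqref{eq:cone} for $X$ and apply \eqref{eq:pos}. If $k(\fa)<0$, obtain $g_\fa$ from \eqref{eq:cone} for $Y$ and apply \eqref{eq:neg}. When $Y$ is nef and all $w_j$ vanish, only the first case occurs, and the theorem is that of Coates and Givental \cite{CG}.
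\end{remark}

\section{Quantum Lefschetz theorem}\label{sec:lefschetz}

\subsection{Quantum Lefschetz with non-toric insertions}
We return to the toric setting of \S\ref{sec:toric}.

\begin{thm}\label{thm:algorithm}
Assume \eqref{star}. There is an explicit algorithm which computes the descendant Gromov--Witten and quasimap invariants of $Y$ with insertions in $A(Y)$ from the invariants of the toric varieties $X_\tau$. If $\dim\Delta\geq4$, it computes the Gromov--Witten invariants in each class of $H_2(Y)$.
\end{thm}

\begin{proof}
For $\beta\in H_2(X_\tau)$ and $a_1,\dots,a_n\in A(Y_\tau)$, put
\[
\Phi=(\ev_0)_*\left(\frac{\prod_{j=1}^n\ev_j^*(a_j)\psi_j^{b_j}}{z-\psi_0}\cap\virt{\Mbar_{0,n+1}(Y_\tau,\beta)}\right).
\]
We compute $\Phi$, and show at the same time that its coefficients lie in $A(Y_\tau)$. The induction is on $\dim Y_\tau$, then on the degree of $\beta$ with respect to an ample class, and then on $n$.

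Suppose first that $F_\tau$ is an edge. Each component of $Y_\tau$ is a nef divisor in $X_\tau$, and all its cohomology is restricted. Its invariants are therefore given by Theorem \ref{thm:recursion} with all weights zero, and they are the same for each component. The space $A(Y_\tau)$ is the whole cohomology if the edge is split, and the diagonal subspace otherwise. The claim follows in both cases.

Now let $\dim F_\tau\geq2$. We may assume that each $a_j$ is either restricted or a boundary class coming from a cone $\sigma_j\supsetneq\tau$. Let $n'$ be the number of boundary classes. For each ray $\rho$ of the fan of $X_\tau$, let $n_\rho$ be the number of them with $\rho\in\sigma_j$. In each of the following two cases we apply Theorem \ref{thm:recursion}, with parameters $t_1,\dots,t_n$ and with $\fa=q^\beta t_1\cdots t_n$.

\smallskip
\emph{Case 1: $D_\rho\cdot\beta<n_\rho$ for some $\rho$.}
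Put $B=Y_\tau\cap D_\rho$. If $B$ is empty, then $D_\rho\cdot\beta<0$ and the moduli space is empty. Otherwise use the pair $B\subset Y_\tau$. Give $t_j$ weight $-1$ if $a_j$ is a boundary class with $\rho\in\sigma_j$, and weight zero otherwise. Then $k(\fa)=D_\rho\cdot\beta-n_\rho<0$. Each $a_j$ of weight $-1$ is the push-forward of a class $a_j'\in A(B)$. Prescribe the inputs
\[
\sum_{w_j=0}t_ja_j(-z)^{b_j}\ \text{ on }Y_\tau,\qquad
\sum_{w_j=-1}t_ja_j'(-z)^{b_j}\ \text{ on }B.
\]

\emph{Case 2: $D_\rho\cdot\beta\geq n_\rho$ for all $\rho$.}
By \eqref{star}, choose a lattice point $m\in F_\tau$ on no split edge of $F_\tau$. Since $m\notin F_{\sigma_j}$, some $\rho\in\sigma_j$ has $\hgt_\rho(m)\geq1$. Therefore
\[
L\cdot\beta=\sum_\rho\hgt_\rho(m)\,D_\rho\cdot\beta\ \geq\ \sum_\rho\hgt_\rho(m)\,n_\rho\ \geq\ n'.
\]
Use the pair $Y_\tau\subset X_\tau$. Give $t_j$ weight $-1$ if $a_j$ is a boundary class, and weight zero otherwise. Then $k(\fa)=L\cdot\beta-n'\geq0$. Each $a_j$ of weight zero is the restriction of a class $a_j'$ on $X_\tau$. Prescribe the inputs
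\[
\sum_{w_j=0}t_ja_j'(-z)^{b_j}\ \text{ on }X_\tau,\qquad
\sum_{w_j=-1}t_ja_j(-z)^{b_j}\ \text{ on }Y_\tau.
\]

In either case, push all curve classes forward to $X_\tau$. Let $h$ be the member of the resulting pair $(f,g)$ which lies on $\LL_{Y_\tau}$. Its coefficient of $t_j$ is $a_j(-z)^{b_j}$.

Run the recursion of Remark \ref{rem:run} over the proper divisors of $\fa$. This uses invariants of $B$ or of $X_\tau$, and invariants of $Y_\tau$ which come earlier in the induction. By Lemma \ref{lem:A} and the inductive hypothesis, the coefficients on $B$ and $Y_\tau$ stay in $A(B)$ and $A(Y_\tau)$. So all the invariants used are known. By the sign of $k(\fa)$, the last coefficient $h_\fa$ is computed from $B$ in Case 1 and from $X_\tau$ in Case 2. It too lies in $A(Y_\tau)[z,z^{-1}]$.

On the other hand, \eqref{eq:cone} expresses $[h_\fa]_-$ as $\Phi$ plus terms of smaller degree, or of the same degree with fewer markings. Those terms are known and lie in $A(Y_\tau)[z^{-1}]$. This computes $\Phi$ and completes the induction. Descendants at the marking $x_0$ are the coefficients of $\Phi$, so all the Gromov--Witten invariants in the statement are obtained.

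If $\dim\Delta\geq4$, then $H^2(Y)\subseteq A(Y)$. The divisor equation then separates the finitely many effective classes of $Y$ lying over $\beta$.

Finally, consider quasimaps to $Y$, for the presentation by Cox coordinates. By the wall-crossing formula \cite[\S1.11]{Zh}, their invariants are Gromov--Witten invariants with additional insertions of the polynomial part of the $I$-function. Since $L$ is nef, this is the usual hypergeometric series, whose coefficients are restricted classes.
\end{proof}

\section{Calabi--Yau threefolds}\label{sec:CY}

\subsection{Setup}\label{sec:setup}
Let $\Delta$ be a four-dimensional reflexive polytope with polar $\Delta^\circ$. Choose a regular triangulation of $\partial\Delta^\circ$ which uses all lattice points. The associated toric variety is singular only at fixed points, which $Y$ avoids. We resolve these to obtain $X$. Then $Y$ is one of Batyrev's smooth Calabi--Yau threefolds \cite{Bat}. We write $N_\beta=\deg\virt{\Mbar_{0,0}(Y,\beta)}$.

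The rays with $F_\rho=E$ correspond to the interior lattice points of the polygon $E^*\subset\Delta^\circ$ dual to $E$. Let $\varphi$ be the piecewise linear function on $E^*$ equal to $1$ at these points and to $0$ at the boundary lattice points.

\begin{dfn}
The triangulation is \emph{adapted} if $\varphi$ is concave on $E^*$ for every split edge $E$.
\end{dfn}

Adapted triangulations exist. Assign the value $0$ to the lattice points on the edges of $\Delta^\circ$, and $1$ to the other lattice points of $\partial\Delta^\circ$. On each facet, the concave envelope takes these same values at the lattice points. A small generic strictly concave perturbation gives a regular triangulation which uses all lattice points and refines the domains of linearity of the envelope.

Two triangulations give birational Calabi--Yau threefolds, which are connected by flops \cite{Ko}. A flop preserves $N_\beta$ away from the flopping ray, and identifies the invariants of the flopping and flopped rays \cite{LR}. From now on we assume that the triangulation is adapted.

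For each split edge, \emph{mark} all of its roots but one. Let $P\subset Y$ be the sum of the components of the divisors $Y_\rho$ which lie over marked roots. Let $\tX$ be obtained from $X$ by blowing up the components of $P$ one after another. Each centre is a smooth divisor in $Y$. So the strict transform of $Y$ is isomorphic to $Y$, and its normal bundle is
\[
\tL=L|_Y-P.
\]
An unmarked component of $Y_\rho$ is the difference of $D_\rho|_Y$ and the marked components. By Lemma \ref{lem:A}, the map $H^2(\tX)\to H^2(Y)$ is therefore surjective.

\subsection{The invariants of the blow-up}
We fix the order of the blow-ups and write down equations. Let $E$ be a split edge, with rays $\rho_1,\dots,\rho_r$ and marked roots $p_1,\dots,p_{k_E-1}$. Write $\chi^{m_E}=u^+/u^-$ as a ratio of coprime Cox monomials, and put
\[
a_{l,0}=u_{\rho_l},\qquad b_{0,j}=u^+-p_ju^- .
\]
The component of $Y_{\rho_l}$ over $p_j$ is $\{a_{l,0}=b_{0,j}=0\}$. Take the pairs $(l,j)$ in lexicographic order. At step $(l,j)$, pass to a split $\PP^1$-bundle with fibre coordinates $(a_{l,j}:b_{l,j})$ and impose
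\begin{equation}\label{eq:grid}
a_{l,j}\,b_{l-1,j}=b_{l,j}\,a_{l,j-1}.
\end{equation}
This is the blow-up of $\{a_{l,j-1}=b_{l-1,j}=0\}$, and this locus is the required divisor of $Y$. Indeed, near the fibre over $p_j$, the equation of $Y$ is a unit times $b_{0,j}$ plus a multiple of $u_{\rho_1}\cdots u_{\rho_r}$. After the earlier blow-ups it is a unit times $b_{l-1,j}$ plus a multiple of $u_{\rho_l}\cdots u_{\rho_r}$. Centres over different roots or different edges are disjoint.

Doing this for all split edges gives an embedding $\iota\colon\tX\hookrightarrow X^\sharp$ as a complete intersection in a smooth projective toric variety. Let $C_\nu$ be the classes of the equations \eqref{eq:grid}, and let $D$ run over the toric divisors of $X^\sharp$.

\begin{prop}\label{prop:blowup}
The map $\iota_*$ is injective on cohomology, and the series $I^{\tX}$ defined by
\begin{equation}\label{eq:hyper}
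\iota_*I^{\tX}=z\sum_\beta q^\beta\,\frac{\prod_\nu C_\nu\hg{C_\nu}{C_\nu\cdot\beta}}{\prod_D\hg{D}{D\cdot\beta}}
\end{equation}
lies on $\LL_{\tX}$ and determines it. The sum is over effective classes of $X^\sharp$. When $C_\nu\cdot\beta<0$, the factor $C_\nu$ cancels the factor $C_\nu^{-1}$ in $\hg{C_\nu}{C_\nu\cdot\beta}$.
\end{prop}

\begin{proof}
The cohomology of each centre is restricted from $X$. So $H^*(\tX)$ is generated by divisors, and these come from $X^\sharp$. By Poincar\'e duality $\iota_*$ is injective.

Give $b_{l,j}$ weight $l$, and give all other Cox coordinates weight zero. The leading terms $b_{l,j}a_{l,j-1}$ of the equations \eqref{eq:grid} are pairwise coprime. So the equations form a regular sequence, and $\tX$ is a GIT quotient of an affine complete intersection. The quasimap $I$-function of such a quotient lies on its cone, with no convexity assumption \cite{Wa,Zh}. Its coefficient of $q^\beta$ is supported where the Cox coordinates of negative degree and the equations of non-negative degree vanish, and its push-forward is the summand in \eqref{eq:hyper}.

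Since $H^*(\tX)$ is generated by divisors, this series extends to an explicit big $I$-function \cite{CFK,Wa}. Birkhoff factorisation of the latter gives the whole cone.
\end{proof}

\subsection{Curves of negative degree}
The equation of $Y$ in $\tX$ need not extend to $X^\sharp$, so the argument just given does not apply to $Y$. Instead we study the positivity of $\tL$.

Every section of $L$ which vanishes on $P$ gives a section of $\tL$. We use two kinds. The first are the monomials $\chi^m$ with $m$ on no split edge. The second are indexed by the vertices $w$ of $\Delta$:
\[
s_w=\chi^w\Bigl(1+\sum_{E\ni w}(g_{E,w}-1)\Bigr),\qquad
g_{E,w}=\prod_{p\text{ marked}}\bigl(1-\chi^{m_E}/p\bigr).
\]
Here $E$ runs over the split edges through $w$, with $m_E$ pointing away from $w$. Because one root of each edge is unmarked, $s_w$ involves only $w$ and interior points of these edges. Its part on a split edge $E$ is thus $\chi^wg_{E,w}$ if $w\in E$, and zero otherwise. Hence $s_w$ vanishes on $P$.

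\begin{dfn}
Let $F_\tau$ be an exceptional facet, with opposite split edges $E$ and $E'$. Let $p$ and $p'$ be marked roots of these edges. An \emph{exceptional line} is the closure of a connected component of $\{\chi^{m_E}=p,\ \chi^{m_{E'}}=p'\}\subset O_\tau$.
\end{dfn}

These curves lie in $Y$. They do occur. For the quotient of a sextic in $\PP(2,1,1,1,1)$ by the element $\frac16(4,1,1,0,0)$, the facet opposite the first vertex is exceptional, and it carries $25$ exceptional lines.

\begin{lem}\label{lem:negative}
Every irreducible curve $C\subset Y$ with $\tL\cdot C<0$ is an exceptional line.
\end{lem}

\begin{proof}
Let $O_\tau$ contain the generic point of $C$, and put $F=F_\tau$. Let $X\to\overline X$ be the map to the toric variety of $\Delta$. Since $L$ is nef, we have $P\cdot C>0$.

Suppose that $F$ is an edge. Then $C$ is contracted to a marked root in $\overline X$. Near $C$, the divisor $P$ is the restriction of $\sum_{F_\rho=F}D_\rho$. Concavity of $\varphi$ says that the negative of this sum is nef over the affine chart of $\overline X$ belonging to $F$. So $P\cdot C\leq0$, a contradiction.

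Hence $\dim F\geq2$. Then $C$ meets $P$ but does not lie in it, and the image of $C$ in $\overline X$ is a curve. All the sections above vanish on $C$. It follows that every lattice point $m\in F$ lies on a split edge of $F$. Otherwise either $\chi^m$ is one of our sections, or $m$ is a vertex and $s_m$ restricts to $\chi^m$ on $O_\tau$. In particular $F\neq\Delta$.

We next show that the split edges of $F$ are pairwise disjoint. Suppose two of them meet at $w$, with directions $m_1$ and $m_2$. The lattice point $w+m_1+m_2$ is the midpoint of $w+2m_1$ and $w+2m_2$. The split edge containing it therefore contains both of these points, which must be vertices. So any two split edges of $F$ that meet have length two, and lie in a triangle of split edges. The connected component of $w$ in the graph of split edges is thus a complete graph on vertices $w_0,\dots,w_r$, with $r\geq2$ and all edges of length two.

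Put $\zeta_b=\chi^{(w_b-w_0)/2}$. On $O_\tau$ the equations $s_{w_a}=0$ become
\[
\zeta_a+\sum_{b\neq a}c_{ab}\zeta_b=0\quad(0\leq a\leq r),\qquad c_{ab}c_{ba}=1.
\]
The numbers $c_{ab}$ with $a<b$ are general, since the coefficients of $s$ at the midpoints of the edges are independent. The Laurent monomial $c_{01}c_{12}\cdots c_{r-1,r}c_{0r}^{-1}$ occurs exactly once in the determinant of this system. So the determinant is non-zero, and there is no solution in $O_\tau$. This is a contradiction.

The split edges $E_1,\dots,E_c$ of $F$ are therefore disjoint, and $c\geq2$. The equations $s_w=0$ now say that each $\chi^{m_{E_l}}$ is equal to a marked root along $C$. Roots of disjoint edges are independent and general, so the $m_{E_l}$ are linearly independent. Since $C$ is not contracted in $\overline X$, we get $c\leq\dim F-1\leq2$. Thus $F$ is an exceptional facet and $C$ is an exceptional line.
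\end{proof}

\begin{lem}\label{lem:lines}
The exceptional lines are disjoint smooth rational curves, with normal bundle $\OO(-1)^{\oplus2}$ in $Y$ and degree $-1$ on $\tL$. Near each of them, the base ideal of $\tL$ is the ideal of the line.
\end{lem}

\begin{proof}
Let $F=F_\tau$ be an exceptional facet, with split edges $E=[w,w+km]$ and $E'=[w',w'+k'm']$, where $m$ and $m'$ are primitive. Let $\ell$ be the primitive integral affine function on $F$ which is $0$ on $E$ and equal to a constant $h>0$ on $E'$.

We claim that $h=1$. Otherwise put $e=\lfloor h/2\rfloor$, and write a lattice point of the affine span of $F$ at level $e$ as
\[
w+\tfrac eh(w'-w)+\alpha m+\alpha'm'.
\]
The $m'$-coordinates of the lattice vectors in the span of $m$ and $m'$ form a group $\gamma^{-1}\Z$, with $\gamma$ a positive integer. This group contains $h\alpha'$. After translating by such vectors, we may assume that $0\leq\alpha'\leq(h-1)/h$ and $0\leq\alpha<1$. The slice of $F$ at level $e$ is given by $0\leq\alpha\leq k(1-e/h)$ and $0\leq\alpha'\leq k'e/h$. As $k,k'\geq2$, it contains our point. This contradicts the definition of an exceptional facet.

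Locating the linear part of $\ell$ in the fan of $X_\tau$ gives $\ell=\sum_\rho c_\rho\hgt_\rho|_F$. Here the $c_\rho$ are positive integers, and the rays $\rho$ span a cone together with $\tau$. Each of these $\hgt_\rho$ vanishes on $E$. It takes values in $\{0,1\}$ on the three or more lattice points of $E'$, so it is constant there. It is not identically zero on $F$. Hence $\ell=\hgt_\rho|_F$ for a single ray $\rho$.

The cone spanned by $\tau$ and $\rho$ has face $E$, so the segment $[v_\tau,v_\rho]$ passes through the interior of $E^*$. There $\varphi$ is positive, by concavity. Since $\varphi(v_\tau)=0$, we get $\varphi(v_\rho)=1$, that is, $F_\rho=E$. In the same way $1-\ell=\hgt_{\rho'}|_F$ for a ray with $F_{\rho'}=E'$. The sum $v_\rho+v_{\rho'}$ is a multiple of $v_\tau$, and pairing with $w$ shows that it equals $v_\tau$.

The two cones spanned by $\tau,\rho$ and by $\tau,\rho'$ therefore define an open subset
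\[
\operatorname{Tot}\OO_{\PP^1}(-1)\times(\CC^*)^2\subset X,
\]
with Cox coordinates $u=u_\tau$, $x=u_\rho$ and $x'=u_{\rho'}$. The exceptional lines of $F$ are copies of the zero section over finitely many points of $(\CC^*)^2$. Lines of different facets lie in different torus orbits. So all the lines are smooth, rational and disjoint.

Every monomial outside $E\cup E'$ is divisible by $uxx'$. On our open set we can thus write
\[
s=x'\phi+x\phi'+uxx'\kappa ,
\]
where $\phi$ and $\phi'$ are local coordinates on $(\CC^*)^2$ centred at a given line $\Lambda$. On $Y$ there is then a section $\eta$ of $\OO(-1)$ with
\[
\phi+ux\kappa=x\eta,\qquad \phi'=-x'\eta .
\]
Near $\Lambda$, the ideal of $\Lambda$ in $Y$ is $(u,\eta)$, which gives the normal bundle. The divisor $P$ is $\{xx'=0\}$, so $\tL\cdot\Lambda=1-2=-1$. In particular every section of $\tL$ vanishes on $\Lambda$. Finally, the sections of $\tL$ given by $\chi^0$ and $s_{w'}$ are, up to units, $u$ and $\eta$ plus a multiple of $u$. They generate the ideal of $\Lambda$.
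\end{proof}

Many effective classes can have negative degree on $\tL$, since one may add a large multiple of a line to any curve. The next result shows that these do not contribute.

\begin{prop}\label{prop:vanishing}
If $\tL\cdot\beta<0$, then $N_\beta=\sum 1/d^3$. The sum is over the pairs $(\Lambda,d)$ with $\Lambda$ an exceptional line and $\beta=d[\Lambda]$.
\end{prop}

\begin{proof}
Let $\pi\colon Y'\to Y$ be the blow-up of all exceptional lines, with exceptional divisor $G$. By Lemma \ref{lem:lines}, the class $\pi^*\tL-G$ has no base points on $G$. So it has non-negative degree on every irreducible curve meeting $G$. By Lemma \ref{lem:negative} the same holds for curves disjoint from $G$. Thus it is nef.

Following \cite{LR}, degenerate $Y$ to the union of $Y'$ with one copy of $\PP(\OO(-1)^{\oplus2}\oplus\OO)$ for each line, and apply the degeneration formula \cite{LR,Li}. We have $K_{Y'}=G$. So relative maps to $(Y',G)$ with a non-empty contact partition $\mu$ have virtual dimension $\operatorname{length}(\mu)-2|\mu|<0$. Only curves lying entirely on one side can therefore contribute.

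A contribution from $Y'$ has an effective class $\beta'$ with $G\cdot\beta'=0$ and $\pi_*\beta'=\beta$. Then $\tL\cdot\beta=(\pi^*\tL-G)\cdot\beta'\geq0$, which is excluded. The contributions from the other side are the degree $d$ covers of the lines. Each gives $1/d^3$ by the multiple cover formula.
\end{proof}

\subsection{Mirror formula}

\begin{thm}\label{thm:CY}
Let $\Delta$ be any four-dimensional reflexive polytope, and let $i\colon Y\hookrightarrow\tX$ be as above.
\begin{enumerate}
\item[(i)] If $\Delta$ has no exceptional facet, then $Y$ is nef in $\tX$, and
\[
\sum_\beta q^\beta\prod_{j=1}^{Y\cdot\beta}(Y+jz)\cdot i^*J^{\tX}_\beta(z)\ \in\ \LL_Y .
\]
This series determines $N_\beta$ for each $\beta\in H_2(Y)$.
\item[(ii)] For every $\Delta$, the series \eqref{eq:hyper}, Proposition \ref{prop:vanishing} and the recursion \eqref{eq:pos}, \eqref{eq:neg} determine $N_\beta$ for each $\beta\in H_2(Y)$.
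\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:recursion} to $Y\subset\tX$, with no parameters and with all prescribed inputs zero. The map $H_2(Y)\to H_2(\tX)$ is injective, because $H^2(\tX)\to H^2(Y)$ is surjective. For a class $\beta$ of $Y$, equation \eqref{eq:cone} together with the divisor and dilaton equations gives
\begin{equation}\label{eq:extract}
[g_\beta]_-=N_\beta\left(\frac{\beta}{z}-\frac{2[\mathrm{pt}]}{z^2}\right)+\cdots .
\end{equation}
The omitted terms involve only earlier coefficients of $g$ and invariants of smaller degree.

Now use induction on the degree, running the recursion of Remark \ref{rem:run}. The invariants of $\tX$ are known by Proposition \ref{prop:blowup}. If $Y\cdot\beta\geq0$, they give $f_\beta$. Then \eqref{eq:pos} gives $g_\beta$, and \eqref{eq:extract} gives $N_\beta$. If $Y\cdot\beta<0$, then $N_\beta$ is given by Proposition \ref{prop:vanishing}, or is zero if $\beta$ does not come from $Y$. This gives $g_\beta$, and \eqref{eq:neg} gives $f_\beta$. We have proved (ii).

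If there is no exceptional facet, then $\tL=\OO(Y)|_Y$ is nef by Lemma \ref{lem:negative}. Hence $Y$ is nef in $\tX$. In that case $f=J^{\tX}$, and $g$ is the series in (i).
\end{proof}

\subsection{Comparison with earlier work}
Fan and Lee \cite{FL} use localisation on the deformation to the normal cone to obtain an algorithm for restricted invariants, in all genera and subject to a degree bound. We owe the choice of master space to them and to Iritani's work on blow-ups \cite{Ir}. The method of comparing poles is due to Givental \cite{Giv} and Brown \cite{Br}. Corrections to mirror formulae which come from a non-nef divisor also appear in the relative setting, in work of You \cite{You}. What we need from Theorem \ref{thm:recursion} is its two-sided form with parameters of negative weight, since these carry the insertions that are not restricted.

The idea of changing the ambient space to capture non-toric parameters is well established. Mavlyutov \cite{Ma} uses it on the mirror side, to realise non-polynomial deformations as complete intersections. Extended GIT presentations are used by Wang \cite{Wa} and by Janda, Sultani and Zhou \cite{JSZ}. The latter authors compute a non-ambient insertion for a complete intersection in a weighted projective stack. We do not know an earlier mirror formula which separates the curve classes of every Batyrev threefold. Our argument does not require $Y$ itself to become a toric complete intersection.

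For complete intersections in projective space, invariants with primitive insertions are studied in \cite{Hu,ABPZ}. In dimension at least three no new curve classes arise there. Degeneration gives another approach to the invariants of toric hypersurfaces, in all genera \cite{MP,MR}.

\appendix
\section{A lemma on twisted cones}\label{app}

The following is the hypergeometric modification of Coates and Givental \cite{CG}, in a form which allows the parameters to have degrees. The argument is that of \cite[\S4]{CCIT}.

\begin{applem}\label{lem:twist}
Let $h=\sum\fb\,h_\fb\in\LL_Z$, where $\fb$ runs over monomials in the Novikov variables and further independent parameters. Let $L_1,\dots,L_r$ be line bundles on which $\CC^*$ acts with non-zero weights, with equivariant Chern classes $A_l$. Let $d_l$ be additive integer functions of $\fb$ with $d_l(q^\beta)=L_l\cdot\beta$. Then the expansion at $z=0$ of
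\[
\sum_\fb\frac{\fb\,h_\fb}{\prod_l\hg{A_l}{d_l(\fb)}}
\]
lies on the cone of $Z$ twisted by the inverse equivariant Euler class of $\bigoplus_lL_l$.
\end{applem}

\begin{proof}
Work with a general multiplicative class, equal to $\exp\mathbf s(c)$ on a line bundle with first Chern class $c$. Let $\mathbf G(c,z)$ be the Bernoulli series satisfying $\mathbf G(c+z,z)-\mathbf G(c,z)=\mathbf s(c+z)$. It has a simple pole at $z=0$. Put $c_l=c_1(L_l)$. By the divisor equation and a rescaling of the parameters, the family
\[
h(y)=\sum_\fb\fb\,h_\fb\exp\Bigl(\sum_ly_l\bigl(c_l/z+d_l(\fb)\bigr)\Bigr)
\]
lies on $\LL_Z$. Operators of the form $\exp(z^{-1}\mathbf F(z\partial_y,z))$, with $\mathbf F$ a power series, preserve families on the cone \cite[\S4]{CCIT}. Applying one of them and setting $y=0$ shows that
\[
\sum_\fb\fb\,h_\fb\exp\sum_l\mathbf G\bigl(c_l+d_l(\fb)z,\,z\bigr)\ \in\ \LL_Z .
\]
By quantum Riemann--Roch \cite{CG}, multiplication by $\exp(-\sum_l\mathbf G(c_l,z))$ carries $\LL_Z$ to the twisted cone. Now use the difference equation for $\mathbf G$, and specialise the class on each $L_l$ to the inverse equivariant Euler class.
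\end{proof}

\end{document}
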